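\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\bo}{\partial M}
\newcommand{\set}{\setminus 0}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{\mathcal O}}

\title[Global scattering rigidity with trapping]{Global scattering rigidity for Hamiltonian systems with hyperbolic trapping, with applications to Finsler and Riemannian geometry}
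\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global scattering rigidity theorem for positive homogeneous Hamiltonians $H$ on $T^*M\set$, where $M$ is compact with strictly convex boundary and the trapped set is hyperbolic or empty. The scattering relation determines the travel times up to the integrals of a closed one-form. Together with the travel times, it determines $H$ up to a homogeneous canonical transformation which is smooth everywhere, including at glancing and trapped rays. For even Hamiltonians, the scattering relation alone suffices. As an application, reversible Finsler metrics of this kind with the same scattering relation have smoothly conjugate geodesic flows, and Riemannian surfaces of Anosov type are determined up to isometry by their scattering relation. This proves, in dimension two, conjectures of Ceki\'c, Guillarmou and Lefeuvre, and of Guedes Bonthonneau, Guillarmou and J\'ez\'equel.
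\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the recovery of a positive Hamiltonian $H(x,\xi)$, homogeneous of order two on $T^*M\set$, from the scattering relation of its flow on a compact manifold $M$ with boundary. Eptaminitakis and Stefanov \cite[Theorem~2.1]{ES} proved a semi-global theorem for this problem. Near a fixed bicharacteristic of finite length which meets the boundary transversally at both ends, the scattering relation and the travel times determine $H$ up to a homogeneous canonical transformation $\kappa$. They note that a global version calls for an analysis at the glancing rays. When there is trapping, a more serious obstacle appears. The map $\kappa$ is built by following the flow from the boundary, so it is not defined on the trapped set, and the obvious bounds on its derivatives grow exponentially with the time needed to reach the boundary.

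Our main result, Theorem~\ref{thm_main}, is a global theorem which covers both kinds of rays. Unlike the local theorem, it assumes that the boundary is strictly convex for the flow and that the trapped set is hyperbolic, possibly empty. The dimension is arbitrary, conjugate points are allowed, and $H$ need not be convex in $\xi$. We show that two Hamiltonians with the same scattering relation have travel times which differ by the integrals of a closed one-form. If the travel times agree, the Hamiltonians are related by a canonical transformation defined and smooth on all of $T^*M\set$. The one-form cannot be dropped in general, see Example~\ref{ex_b}. It does drop out for even Hamiltonians, and then no travel times are needed.

We apply this to Finsler and Riemannian metrics. Theorem~\ref{thm_F} is a global version, with trapping, of the Finsler result in \cite[Theorem~5.1]{ES}. A Riemannian manifold is said to be of Anosov type if it has strictly convex boundary, a hyperbolic trapped set and no conjugate points. Negatively curved manifolds with strictly convex boundary are examples. Ceki\'c, Guillarmou and Lefeuvre \cite[Conjecture~1.7]{CGL} conjectured that in this class the metric is determined by the lens data. Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{GGJ} conjectured that the scattering relation is enough. Theorem~\ref{thm_surf} proves both conjectures for surfaces. In higher dimensions we obtain a smooth conjugacy of the geodesic flows, but we do not prove that it comes from an isometry.

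Simple surfaces are rigid by \cite{PU,Wen}, and for $n\ge3$ lens rigidity holds under a convex foliation condition \cite{SUV}. For surfaces of Anosov type, Guillarmou \cite{G} recovered the conformal class from the scattering relation; the conformal factor was left open. Negatively curved cylinders are lens rigid by \cite{CH}. Lens rigidity for sufficiently close metrics of Anosov type was proved in \cite{CGL}, for surfaces and in non-positive curvature, and scattering rigidity for analytic metrics in \cite{GGJ}. If the data are \emph{marked} by the homotopy classes of the geodesics, surfaces are rigid by \cite{GM} in negative curvature, and by Erchenko and Lefeuvre \cite{EL} in general; we use the latter result. As explained in \cite{GGJ}, the difficulty with unmarked data is that they do not a priori yield a conjugacy of the flows. This is the difficulty we remove. On the dynamical side, Katz \cite{Katz} recovers non-trapping Reeb flows from boundary data, and Noakes and Stoyanov \cite{NS} use a conjugacy off the trapped set for billiards. Florio and Leguil \cite{FL} prove Whitney smoothness of conjugacies between basic sets of three-dimensional contact flows, starting from a given orbit equivalence of those sets.

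The core of the proof is a uniform bound on the local conjugacies near the trapped set. We restrict them to unstable discs. Since the backward flow contracts the discs, a derivative of high order is controlled by the lower order ones, as in Sternberg's theorem \cite{St} or in the radial estimates of \cite{DG}. The lower order derivatives are in turn controlled by the high one and by their values on a sufficiently dense set of points which escape quickly, where the data give direct information. To close this nonlinear estimate, we let the second flow lag behind the first by a large, bounded amount. As the travel times are unknown, we measure the lag by unstable Jacobians, an idea related to Parry's synchronization \cite{Parry}. The graph transform and bounded distortion arguments we use are standard \cite{FH}.

The paper is organized as follows. Section~\ref{sec_2} introduces the data and states the main theorem. In section~\ref{sec_3} we treat the glancing rays and define the local conjugacies. Section~\ref{sec_4} contains the estimates near the trapped set, and section~\ref{sec_5} completes the proof. The geometric applications are in section~\ref{sec_6}.

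\section{The scattering relation and the travel times. The main result}\label{sec_2}

\subsection{Preliminaries}
Let $M$ be a smooth compact connected manifold of dimension $n\ge2$ with non-empty boundary, and let $\rho$ be a boundary defining function. Let $H\in C^\infty(T^*M\set)$ be positive, and positively homogeneous of order two in $\xi$. Set
\[
N=S^*M=\{H=1/2\},
\]
with projection $\pi:N\to M$. Then $N$ is compact and connected, and its fibers are star-shaped spheres. The form $\alpha=\xi\,\d x$ is a contact form on $N$, whose Reeb field is the Hamiltonian field $X=X_H$. Its flow $\Phi^t$ preserves $\alpha$ and the volume form $\alpha\wedge(\d\alpha)^{n-1}$.

We split $\p N$ into the incoming and outgoing sets $\p_\pm N=\{\pm X\rho>0\}$ and the glancing set $\p_0N=\{X\rho=0\}$. Our first assumption is strict convexity:
\begin{equation}\label{A1}\tag{A1}
X^2\rho<0\quad\text{on }\p_0N .
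\end{equation}
Let $\ell_+(z),\ell_-(z)\in[0,\infty]$ be the forward and backward exit times of $z\in N$. By \eqref{A1}, an orbit meets $\p N$ only at its endpoints. The functions $\ell_\pm$ are continuous, and they are smooth away from $\p_0N$ wherever they are finite. Set
\[
K_\pm=\{\ell_\pm=\infty\},\qquad K=K_+\cap K_-,\qquad U_t=\{\ell_+>t,\ \ell_->t\}.
\]
The \emph{trapped set} $K$ is a compact subset of the interior $N^\circ$, and the sets $U_t$ form a basis of its neighborhoods. Our second assumption is that
\begin{equation}\label{A2}\tag{A2}
K\text{ is hyperbolic or empty.}
\end{equation}
Hyperbolicity means that there is a continuous invariant splitting $TN|_K=\R X\oplus E^s\oplus E^u$ such that $\d\Phi^t|_{E^s}$ and $\d\Phi^{-t}|_{E^u}$ decay exponentially and uniformly as $t\to\infty$. Both bundles lie in $\ker\alpha$ and are isotropic for $\d\alpha$, so both have rank $n-1$.

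\subsection{The scattering relation and the travel times}
For $e\in\p_+N$, let $\gamma_e$ be the maximal orbit issued from $e$, and let $\ell(e)=\ell_+(e)$ be its travel time. The scattering relation is the map
\[
\hat S^H:\p_+N\setminus K_+\to\p_-N\setminus K_-,\qquad e\mapsto\Phi^{\ell(e)}(e).
\]
Let $(\tilde M,\tilde H)$ be a second system with $\p\tilde M=\bo$. Objects related to it carry a tilde. As in \cite{ES}, covectors over the boundary are compared through their restrictions $\iota^*(x,\xi)\in T^*\bo$. Since many unit covectors may have the same restriction, one has to say which of them correspond to each other. In \cite{ES} this is done by choosing local inverses of $\iota^*$. The global counterpart is the following.

\begin{definition}\label{def_same}
A \textbf{boundary identification} is a diffeomorphism $\psi:\p N\to\p\tilde N$ with $\iota^*\circ\psi=\iota^*$ and $\psi(\p_\pm N)=\p_\pm\tilde N$. We say that $H$ and $\tilde H$ have the \textbf{same scattering relation}, relative to $\psi$, if $\psi$ maps the domain of $\hat S^H$ onto that of $\hat S^{\tilde H}$, and $\hat S^{\tilde H}\circ\psi=\psi\circ\hat S^H$.
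\end{definition}

For Finsler and Riemannian metrics no choice is involved, since $\psi$ is determined by the data, see Lemma~\ref{lemma_psi}.

\subsection{Rigidity results}

\begin{theorem}[Global rigidity for Hamiltonian systems]\label{thm_main}
Let $H$ and $\tilde H$ satisfy \eqref{A1} and \eqref{A2}, and assume that they have the same scattering relation relative to $\psi$.
\begin{enumerate}[leftmargin=.8cm,label=(\alph*)]
\item There is a smooth closed one-form $b$ on $M$, vanishing near $\bo$, such that
\begin{equation}\label{eq_b}
\tilde\ell(\psi(e))=\ell(e)+\int_{\pi\circ\gamma_e}b\qquad\text{for all }e\in\p_+N\setminus K_+ .
\end{equation}
\item If $\tilde\ell\circ\psi=\ell$, then there is a unique homogeneous canonical transformation $\kappa$ of $T^*M\set$ onto $T^*\tilde M\set$, smooth up to the boundary, with
\[
\kappa^*\tilde H=H,\qquad \kappa|_{\p N}=\psi .
\]
In particular, $\iota^*\circ\kappa=\iota^*$ over $\bo$.
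\item The equality $\tilde\ell\circ\psi=\ell$ is automatic in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $H$ and $\tilde H$ are even in $\xi$, and $\psi$ is odd;
\item $H^1(M,\bo;\R)=0$;
\item $K=\emptyset$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{remark}
A map $\kappa$ as in (b) conjugates the flows, so its existence forces the scattering relations and the travel times to agree. Thus (b) describes the gauge completely. It implies, for example, that the data determine the periods and the linearized Poincar\'e maps of all closed orbits, none of which reaches the boundary.
\end{remark}

\begin{example}\label{ex_b}
Part (a) is sharp. Let $b$ be any small closed one-form vanishing near $\bo$, and define $\tilde H$ by $\tilde N=\{(x,\xi+b(x)):(x,\xi)\in N\}$. The translation by $b$ is symplectic and pulls $\alpha$ back to $\alpha+\pi^*b$. Hence it takes the flow of $H$ to a smooth time change of the flow of $\tilde H$. Therefore $\tilde H$ satisfies \eqref{A1} and \eqref{A2}, the scattering relations agree, and \eqref{eq_b} holds with this $b$. On the cylinder $\d r^2+\cosh^2r\,\d\theta^2$, $|r|\le1$, take $b=\d u(r)$ with $u$ constant near each end and $u(1)\ne u(-1)$. Then the travel times differ, and no $\kappa$ exists.
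\end{example}

\section{Conjugacy away from the trapped set}\label{sec_3}

We work under the hypotheses of Theorem~\ref{thm_main} until the end of section~\ref{sec_5}. The condition $\iota^*\circ\psi=\iota^*$ gives $\psi^*\tilde\alpha=\alpha$ on $\p N$. Sections~\ref{sec_3} and~\ref{sec_4} use only this identity and the contact structures. We may therefore reverse time in them, by replacing $(\alpha,X)$ with $(-\alpha,-X)$ in both systems.

The orbit of a point $z\in N\setminus K$ has an endpoint $e\in\p N$. Let $\tO(z)$ be the maximal orbit in $\tilde N$ with endpoint $\psi(e)$. By Definition~\ref{def_same}, it does not depend on the choice of $e$, and it is trapped in the future, or in the past, exactly when the orbit of $z$ is.

\subsection{Glancing rays}
The first variation argument below goes back to Michel \cite{Mi}, see also \cite{CW}. The use of Whitney's theorem at glancing rays is as in \cite{PU}.

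\begin{lemma}\label{lemma_bdry}
The function $\tilde\ell\circ\psi-\ell$ is locally constant on $\p_+N\setminus K_+$, and it vanishes near $\p_0N$. For small $\delta>0$, $\psi$ extends to a diffeomorphism $\kappa_\p$ of $V=\{\min(\ell_+,\ell_-)<\delta\}$ onto the corresponding set $\tilde V$, with $\kappa_\p^*\tilde\alpha=\alpha$ and $\kappa_\p(z)\in\tO(z)$.
\end{lemma}

\begin{proof}
Since the flow preserves $\alpha$ and $\alpha(X)=1$, we have $(\hat S^H)^*\alpha-\alpha=\d\ell$, and the same for $\tilde H$. Hence $\d(\tilde\ell\circ\psi-\ell)=0$.

Near $e_0\in\p_0N$, extend $X$ past the boundary and choose coordinates $(y,s)$ with $X=\p_s$. By \eqref{A1} and the Malgrange preparation theorem, after shifting $s$ by a function of $y$, $\rho$ is a positive multiple of $p(y)-s^2$. Here $\d p\ne0$ because $\d\rho\neq0$, so we can take $y=(y_1,y')$ with $y_1=p$. Then $N=\{s^2\le y_1\}$, and in the coordinates $(y',s)$ on $\p N$,
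\[
\p_+N=\{s<0\},\qquad \hat S^H(y',s)=(y',-s),\qquad \ell=2|s| .
\]
Choose such coordinates near $\psi(e_0)$ too. The function $\tilde\ell\circ\psi-\ell$ is constant on a half-ball in $\p_+N$ centered at $e_0$, and tends to zero at $e_0$. So it vanishes there.

By compactness, we can choose $\delta$ so that $\ell(e)=\tilde\ell(\psi(e))$ whenever one of these numbers is less than $2\delta$. Set
\begin{equation}\label{eq_kappa}
\kappa_\p(z)=\tilde\Phi^{\ell_-(z)}\circ\psi\circ\Phi^{-\ell_-(z)}(z),\qquad\text{or}\qquad
\kappa_\p(z)=\tilde\Phi^{-\ell_+(z)}\circ\psi\circ\Phi^{\ell_+(z)}(z),
\end{equation}
for $\ell_-(z)<\delta$ or $\ell_+(z)<\delta$, respectively. The two formulas agree when both apply, and the inverse is given by the symmetric formulas. Away from $\p_0N$, the map is smooth. It preserves the contact forms there, since $\alpha=\alpha|_{\p N}+\d t$ in the coordinates $(e,t)\mapsto\Phi^t(e)$.

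Near $e_0$, write $\psi(y',s)=(\tilde y',\tilde s)$. Equality of the travel times gives $\tilde s=s$, and equality of the scattering relations shows that $\tilde y'$ is even in $s$. By Whitney's theorem on even functions \cite{Wh}, $\tilde y'=Y(s^2,y')$ with $Y$ smooth. Thus $\kappa_\p(y_1,y',s)=(y_1,Y(y_1,y'),s)$ is smooth near $e_0$. The same argument applies to its inverse.
\end{proof}

\subsection{Sections and branches}
A \emph{section} is a smooth map $\kappa$ from an open subset of $N^\circ\setminus K$ to $\tilde N^\circ$ with $\kappa(z)\in\tO(z)$ for all $z$. Two sections are related by $\kappa'(z)=\tilde\Phi^{s(z)}(\kappa(z))$ with a unique function $s$. This function is smooth, because locally it is a difference of finite values of $\tilde\ell_-$ or of $\tilde\ell_+$. Moreover,
\begin{equation}\label{eq_ds}
(\kappa')^*\tilde\alpha=\kappa^*\tilde\alpha+\d s .
\end{equation}
A \emph{branch} is a section with $\kappa^*\tilde\alpha=\alpha$. A branch is a volume preserving local diffeomorphism which takes $X$ to $\tilde X$. By \eqref{eq_ds}, two branches differ locally by a constant time shift.

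Given $z\in N^\circ\setminus K$ and $\tilde z\in\tO(z)\cap\tilde N^\circ$, there is exactly one germ of a branch which takes $z$ to $\tilde z$. It has the form $\tilde\Phi^{t'}\circ\kappa_\p\circ\Phi^t$, where $\Phi^t(z)$ is as close as we wish to an endpoint of the orbit. This has the following consequence.

\begin{lemma}\label{lemma_short}
If $\ell_+(z),\tilde\ell_+(\tilde z)\le R$, or if $\ell_-(z),\tilde\ell_-(\tilde z)\le R$, then the derivatives at $z$ of the branch through $(z,\tilde z)$, and those of its inverse at $\tilde z$, are bounded in terms of $R$ and of their order only.
\end{lemma}

Here and below, we measure derivatives using fixed finite atlases and Riemannian metrics. When convenient, we regard $\tilde N$ as a subset of a Euclidean space. We also extend both flows to complete flows on closed manifolds containing $N$ and $\tilde N$.

\section{Estimates near the trapped set}\label{sec_4}

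Since $N$ is connected, $K\ne\emptyset$ if and only if $\p N$ meets $K_+\cup K_-$. So $K$ and $\tilde K$ are either both empty or both non-empty. In this section we assume the latter. Constants never depend on the orbit or on the indices $i,j$. We write $\p^mF$ for the $m$-th derivative of $F$, and $\|\p^mF\|$ for the supremum of its norm as a multilinear map.

\subsection{Unstable discs}\label{sec_discs}
All choices below are made for both systems and both time directions at once. Fix $T>0$ so that $f=\Phi^T$ satisfies $\|\d f|_{E^s}\|\le1/10$ and $\|\d f^{-1}|_{E^u}\|\le1/10$ on $K$. Extend $E^s$ and $E^u$ continuously to a neighborhood of $K$. Give $E^{cs}=\R X\oplus E^s$ the norm $|aX+v|^2=a^2+|v|^2$. For $z$ near $K$, set $\chi_z=\exp_z\circ L_z$, where $L_z$ is any linear map taking the factors of $\R^{n-1}\times\R^n$ isometrically onto $E^u(z)$ and $E^{cs}(z)$.

Choose $t_0>T+1$ large and $r>0$ small so that the following holds whenever $z,f(z)\in U_{t_0-1}$. The map
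\[
(f^1,f^2)=\chi_{f(z)}^{-1}\circ f\circ\chi_z
\]
is defined on the product of the balls of radius $r$. Its differential there is within $1/100$, in each block, of a constant matrix $\operatorname{diag}(A,A')$ with $\|A^{-1}\|\le1/10$ and $\|A'\|\le1$. All its derivatives are bounded uniformly in $z$. We are free to decrease $r$ later.

The \emph{slope} of a vector $v=v^u+v^{cs}$ is $|v^{cs}|/|v^u|$. If the slope is at most $1$, then $\d f$ multiplies $|v^u|$ by at least $9$. The slope of the image is then at most $1/8$, and it is less than $1/50$ after each further step. If the slope is at least $1$, then $\d f$ multiplies $|v^{cs}|$ by at most $2$. An orbit is outside $U_{t_0}$ only within time $t_0$ of its endpoints. Hence there are $c,\nu>0$ with
\begin{align}
|\d\Phi^t(z)v|&\ge ce^{\nu t}|v| &&\text{for } z\in U_{t_0-1},\ \operatorname{slope}(v)\le1,\ 0\le t\le\ell_+(z),\label{eq_cone}\\
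\|\d\Phi^t(z)\|&\ge ce^{\nu|t|} &&\text{for } z\in N,\ -\ell_-(z)\le t\le\ell_+(z).\label{eq_growth}
\end{align}

Let $B_{r'}$ be the closed ball of radius $r'$ about $0$ in $\R^{n-1}$, and let $B=B_r$. An \emph{unstable disc} at $z\in U_{t_0}$ is a map
\[
D(x)=\chi_z(x,\varphi(x)),\quad x\in B,\qquad \varphi(0)=0,\quad \operatorname{Lip}\varphi\le1/10 .
\]
For small $r$, such a disc lies in $U_{t_0-1}$, and its tangent vectors have slope at most $1$.

Suppose that $f(z)\in U_{t_0}$ as well. The map $a(x)=f^1(x,\varphi(x))$ differs from $Ax$ by a map with Lipschitz constant at most $1/50$. So $a$ is injective, and by the contraction principle it has an inverse $g:B\to B$ with $g(0)=0$ and $\operatorname{Lip}g\le1/8$. Then $f\circ D\circ g$ is an unstable disc at $f(z)$, the graph transform of $D$. Starting from $D_0$ at $z_0$, we obtain discs $D_j$ at $z_j=f^j(z_0)$ for as long as $z_j\in U_{t_0}$, together with maps $\varphi_j,a_j,g_j$. They satisfy
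\[
D_j=f\circ D_{j-1}\circ g_j=f^j\circ D_0\circ G_j,\qquad G_j=g_1\circ\dots\circ g_j .
\]
Set $J_j=|\det\d G_j(0)|$, with $J_0=1$.

\begin{lemma}\label{lemma_graph}
Let $\varphi_0$ be smooth, with given bounds on all derivatives. Then all derivatives of $\varphi_j,a_j,g_j$ are bounded uniformly in $j$, and for $m\ge1$,
\begin{gather}
\|\p^m(F\circ g_j)\|\le8^{-m}\|\p^mF\|+C_m\sum_{1\le l<m}\|\p^lF\|\quad\text{for all smooth }F\text{ on }B,\label{eq_gain}\\
\|\p^mG_j\|\le C_m2^{-j},\qquad c_0\le \frac{J_{j+1}}{J_j}\le\frac18,\qquad \frac1C\le\frac{|\det\d G_j(x)|}{J_j}\le C\quad (x\in B).\label{eq_dist}
\end{gather}
\end{lemma}

\begin{proof}
Differentiate $\varphi_j\circ a_j=f^2(x,\varphi_{j-1})$ a total of $m\ge2$ times. With $\p_2$ the derivative in the second group of variables, we get
\[
\p^m\varphi_j=(\p_2f^2-\d\varphi_j\,\p_2f^1)\,\p^m\varphi_{j-1}(\d g_j,\dots,\d g_j)+\dots,
\]
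where the omitted terms contain only derivatives of $\varphi_j$ and $\varphi_{j-1}$ of order less than $m$. The first factor has norm at most $2$. By induction on $m$, $\|\p^m\varphi_j\|\le\frac12\|\p^m\varphi_{j-1}\|+C$, which proves the first claim.

Now \eqref{eq_gain} is the chain rule. Applied to $G_j=G_{j-1}\circ g_j$, it gives the first bound in \eqref{eq_dist} by induction on $m$. The second holds because $J_{j+1}/J_j=|\det\d g_{j+1}(0)|$. The third holds because the functions $\log|\det\d g_i|$ are uniformly Lipschitz and the $g_i$ contract by $1/8$.
\end{proof}

We next choose initial discs which are unstable for both flows.

\begin{lemma}\label{lemma_init}
If $r$ is small enough, there are $R_0,r_0>0$ with the following property. For every $e\in\p_+N$ with $\ell(e)>R_0$, there are a time $t(e)\le R_0$, smooth unstable discs
\[
D_0\ \text{ at }\ z_0=\Phi^{t(e)}(e)\in U_{t_0},\qquad \tilde D_0\ \text{ at }\ \tilde z_0=\tilde\Phi^{t(e)}(\psi(e))\in\tilde U_{t_0},
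\]
and an embedding $q:B_{r_0}\to B$ with $q(0)=0$, such that the branch $\kappa_0$ through $(z_0,\tilde z_0)$ satisfies $\kappa_0\circ D_0=\tilde D_0\circ q$ on $B_{r_0}$. We have $\ell_-=t(e)$ on $D_0$ and $\tilde\ell_-=t(e)$ on $\tilde D_0$. The derivatives of $\varphi_0$, $\tilde\varphi_0$, $q$, and the norm of $(\d q)^{-1}$, are bounded uniformly in $e$.
\end{lemma}

\begin{proof}
Let $e_*\in\p_+N\cap K_+$ and $z=\Phi^{t_0+1}(e_*)$. Let $E\subset T_zN$ be a limit point of the $n$-planes $\d f^{-j}E^{cs}(f^j(z))$. It contains $X$. All forward iterates of its non-zero vectors have slope at least $1$, so they grow at most like $2^j$. The iterates of vectors in $E^u(z)$ grow at least like $9^j$ and have slope less than $1/50$. Therefore every $(n-1)$-plane transversal to $E$ is mapped by $\d f^j$, for all large $j$, to a plane of slope less than $1/20$.

Transport $E$ back to $e_*$ by the flow, and construct $\tilde E$ at $\psi(e_*)$ in the same way. Both planes contain the flow direction, so they are transversal to the boundaries. Hence there is an $(n-1)$-plane $P\subset T_{e_*}\p N$ such that $P$ is transversal to $E$ and $\d\psi(P)$ is transversal to $\tilde E$. Foliate a neighborhood of $e_*$ in $\p_+N$ by $(n-1)$-dimensional discs, with the one through $e_*$ tangent to $P$.

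Fix a large $t_*$ of the form $t_0+1+jT$. For all $e$ near $e_*$, the images of the disc through $e$ under $\Phi^{t_*}$ and under $\tilde\Phi^{t_*}\circ\psi$ are, near their centers, graphs with Lipschitz constant at most $1/10$, with uniform bounds. The branch $\kappa_0$, given by the first formula in \eqref{eq_kappa}, maps the first image to the second. Finitely many such neighborhoods cover the compact set $\p_+N\cap K_+$, and their union contains $\{\ell>R_0\}$ for $R_0$ large.
\end{proof}

\subsection{Escaping points and removable singularities}
A set $\mathcal E\subset B$ is \emph{$\eta$-dense} if every point of $B$ is within distance $\eta$ of it. The next lemma rests on the familiar fact that a volume preserving flow has no proper attractors, cf.\ \cite{BR}.

\begin{lemma}\label{lemma_holes}
The sets $K_\pm$ are nowhere dense. For every $\eta>0$ there is $R$ such that, for every unstable disc $D$, the set $\{x\in B:\ell_+(D(x))\le R\}$ is $\eta$-dense.
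\end{lemma}

\begin{proof}
By time reversal it is enough to consider $K_+$. Suppose that one of the claims fails. Then $K_+$ contains a graph $\{\chi_y(x,\varphi(x)):x\in B_{r'}\}$ with $y\in U_{t_0-1}$, $r'>0$, $\varphi(0)=0$ and $\operatorname{Lip}\varphi\le1$. For the second claim this follows from the Arzel\`a--Ascoli theorem and the continuity of $\ell_+$.

The graph transform applies to this graph as well, and multiplies its radius by $8$ until the radius reaches $r$. So for large $j$, its image under $f^j$ contains an unstable disc $D_j$ at $f^j(y)$. On $D_j$ we have $\ell_+=\infty$ and $\ell_-\ge jT$. Hence all limits of the $D_j$ lie in $K$.

Choose $j_l\to\infty$ so that $D_{j_l-i}$ converges for each $i\ge0$. The limits $D^{(i)}$ are centered at the points $f^{-i}(z_*)$, for some $z_*\in K$. The map $f^{-1}$ sends $D^{(i)}$ into $D^{(i+1)}$ and contracts the parameter by $1/8$. Thus the $D^{(i)}$ are local strong unstable manifolds of uniform size, and the whole strong unstable manifold $W^u(z_*)$ lies in $K$.

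The set $Z=\{z\in K:W^u(z)\subset K\}$ is therefore non-empty. It is a union of weak unstable leaves. By the stable manifold theorem \cite{FH}, the local stable and unstable manifolds of points of $K$ depend continuously on the point, so $Z$ is closed. By the same theorem and invariance of domain, the local stable manifolds through a local weak unstable leaf in $Z$ fill a neighborhood of its center. So there is an open set $O\supset Z$ such that $\Phi^t(O)$ converges uniformly to $Z$ as $t\to\infty$.

The flow preserves volume, so $\operatorname{vol}(O)\le\operatorname{vol}(Z)$. The open set $O\setminus Z$ must then be empty. Thus $Z$ is open and closed in the connected manifold $N$, which contradicts $Z\cap\p N=\emptyset$.
\end{proof}

\begin{lemma}\label{lemma_ext}
Let $u$ be smooth on $U_t\setminus K$, and assume that its derivatives of each order $m\ge1$ are bounded. Then $u$ extends smoothly to $U_t$.
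\end{lemma}

\begin{proof}
Let $z\in U_{t_0}\setminus K_-$, and let $z_0=f^{-j}(z)\in U_{t_0}$ with $j$ maximal. Then $\ell_-(z_0)\le t_0+T$. For $r$ small, independently of $z$, the disc $\varphi_0=0$ at $z_0$ avoids $K_-$. Its $j$-th transform is an unstable disc $D$ at $z$ which avoids $K_-$ and has uniformly bounded derivatives. Reversing time, each $z'\in U_{t_0}\setminus K_+$ is the center of a stable disc $D'$ which avoids $K_+$.

For $z$ and $z'$ close to each other, $X$ and the tangent planes of $D$ and $D'$ at their centers are uniformly transversal. By the inverse function theorem, the equation $\Phi^s(D(x))=D'(x')$ has a solution with $|s|+|x|+|x'|\le C\operatorname{dist}(z,z')$. Hence $z$ and $z'$ are joined in $N\setminus K$ by a path of length at most $C\operatorname{dist}(z,z')$.

Work in coordinates near a point of $K$, and let $v$ be $u$ or any of its partial derivatives. Integrating along these paths, we get
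\[
|v(z')-v(z)|\le C|z'-z|,\qquad |v(z')-v(z)-\d v(z)(z'-z)|\le C|z'-z|^2
\]
for $z,z'\notin K_+\cup K_-$. Such points are dense by Lemma~\ref{lemma_holes}. So each $v$ extends continuously, and the extension is differentiable, with the extension of $\d v$ as its differential.
\end{proof}

We also need an elementary interpolation inequality.

\begin{lemma}\label{lemma_int}
Given $m\ge1$ and $\lambda>0$, there are $\eta>0$ and $C$ such that
\[
\sum_{0\le l<m}\|\p^lW\|\le\lambda\|\p^mW\|+C\sup_{\mathcal E}|W|
\]
for all smooth $W$ on $B$, with values in a fixed Euclidean space, and all $\eta$-dense $\mathcal E\subset B$.
\end{lemma}

\begin{proof}
Otherwise there are functions $W_i$ for which the left side equals $1$, $\|\p^mW_i\|\le1/\lambda$, and $|W_i|\le1/i$ on a $1/i$-dense set. A subsequence converges in $C^{m-1}(B)$. The limit vanishes identically and has norm $1$, a contradiction.
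\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop_main}
There are $t_1$ and constants $C_m$ such that every $z\in U_{t_1}\setminus K$ has a branch $\kappa_z$, defined near $z$, with $|\p^m\kappa_z(z)|\le C_m$ for all $m\ge1$.
\end{proposition}

\begin{proof}
By time reversal, it is enough to treat points with $\ell_-(z)<\infty$. Fix $e\in\p_+N$ with $R_0<\ell(e)\le\infty$. Take the discs of Lemma~\ref{lemma_init} and their graph transforms: $D_j$ at $z_j$ for $0\le j\le k$, and $\tilde D_i$ at $\tilde z_i$ for $0\le i\le\tilde k$. Here $k$ and $\tilde k$ are the last indices with $z_j\in U_{t_0}$ and $\tilde z_i\in\tilde U_{t_0}$. They are both finite or both infinite.

\smallskip
\noindent\emph{Step 1. Synchronization.}
The branch through $(z_j,\tilde z_i)$ is $\tilde f^i\circ\kappa_0\circ f^{-j}$. In the parameters of $D_j$ and $\tilde D_i$, it is given near $0$ by $\tilde G_i^{-1}\circ q\circ G_j$. The Jacobian of this map at $0$ is comparable to $J_j/\tilde J_i$. If $k<\infty$, then $\ell_+(z_k)$ and $\tilde\ell_+(\tilde z_{\tilde k})$ are at most $t_0+T$, and Lemma~\ref{lemma_short} gives
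\begin{equation}\label{eq_end}
\tilde J_{\tilde k}\le CJ_k .
\end{equation}

Let $\eps>0$ be small. It will be fixed in Step~3, and until then no constant depends on it. Let $j_0$ be the first index with $J_{j_0}\le\eps$. By \eqref{eq_dist}, $j_0$ is comparable to $\log(1/\eps)$. We only consider $e$ for which such an index $j_0\le k$ exists. For $j_0\le j\le k$, let $i(j)$ be the largest $i$ with $\tilde J_i\ge J_j/\eps$. By \eqref{eq_end}, $i(j)<\tilde k$ if $\eps$ is small. So \eqref{eq_dist} gives
\begin{equation}\label{eq_sync}
c_0\eps\le J_j/\tilde J_{i(j)}\le\eps,\qquad i(j_0)\le p,\qquad 0\le i(j)-i(j-1)\le p,
\end{equation}
with an integer $p$ depending only on $c_0$.

Set
\[
\kappa_j=\tilde f^{i(j)}\circ\kappa_0\circ f^{-j},\qquad h_j=\tilde a_{i(j)}\circ\dots\circ\tilde a_{i(j-1)+1},
\]
with $i(j_0-1)=0$, and with $h_j$ the identity if the composition is empty. Each $h_j$ has at most $p$ factors. Hence there is $r_1>0$ such that $h_j$, and all its partial compositions, map $B_{r_1}$ into $B$ with uniformly bounded derivatives. Let $\Lambda$ be a bound for $\|\d h_j\|$. Define
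\begin{equation}\label{eq_rec}
F_{j_0}=h_{j_0}\circ q\circ G_{j_0},\qquad F_j=h_j\circ F_{j-1}\circ g_j\quad(j>j_0).
\end{equation}
For small $\eps$, $q\circ G_{j_0}$ maps $B$ into $B_{r_1}$, so $F_{j_0}:B\to B$ is defined. If $F_{j-1}(B)\subset B_{r_1}$, then $F_j:B\to B$ is defined as well. Whenever $F_j$ is defined in this way, $\kappa_j$ is a branch near all of $D_j(B)$, and
\begin{equation}\label{eq_F}
\tilde G_{i(j)}\circ F_j=q\circ G_j,\qquad \kappa_j\circ D_j=\tilde D_{i(j)}\circ F_j\qquad\text{on }B .
\end{equation}

\smallskip
\noindent\emph{Step 2. Bounds at the points which escape quickly.}
Assume that $F_j$ is defined on $B$. By \eqref{eq_F}, \eqref{eq_dist} and \eqref{eq_sync},
\begin{equation}\label{eq_det}
\eps/C\le|\det\d F_j|\le C\eps\quad\text{on }B .
\end{equation}
Let $y=D_j(x)$ satisfy $\ell_+(y)\le R$. Then $s=\tilde\ell_+(\kappa_j(y))$ is finite, and at $y$,
\begin{equation}\label{eq_exit}
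\d\tilde\Phi^s\circ\d\kappa_j=\d\kappa_\p\circ\d\Phi^{\ell_+(y)} .
\end{equation}
The right side and its inverse are bounded by a constant $C_R$.

Let $v\in\R^{n-1}$ be a unit vector. By \eqref{eq_F}, the vector $\d\kappa_j\,\d D_j(x)v$ is tangent to $\tilde D_{i(j)}$, so its slope is at most $1$. Its length is comparable to $|\d F_j(x)v|$. Apply to it \eqref{eq_cone} and the trivial bound $\|\d\tilde\Phi^s\|\le Ce^{\nu's}$. This gives
\[
C_R^{-1}e^{-\nu's}\le|\d F_j(x)v|\le C_Re^{-\nu s}.
\]
Comparing with \eqref{eq_det}, we find $e^{-(n-1)\nu's}\le C_R\eps$ and $\eps\le C_Re^{-(n-1)\nu s}$. With $\theta=\nu/((n-1)\nu')$, we conclude that
\begin{equation}\label{eq_hole}
\ell_+(D_j(x))\le R\quad\Longrightarrow\quad |\d F_j(x)|\le C_R\,\eps^\theta,\qquad \tilde\ell_+(\kappa_j(D_j(x)))\le C_R+C\log(1/\eps).
\end{equation}

\smallskip
\noindent\emph{Step 3. Derivatives along the discs.}
Fix $m\ge2$ with $\Lambda8^{-m}\le1/2$. Write
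\[
[F]=\sum_{1\le l<m}\|\p^lF\|,\qquad \delta_1=\min(1,r_1/r).
\]
Suppose that $[F_{j-1}]\le\delta_1$. Since $F_{j-1}(0)=0$, we have $F_{j-1}(B)\subset B_{r_1}$, so $F_j$ is defined on $B$. When we differentiate \eqref{eq_rec} $m$ times, the only term containing $\p^mF_{j-1}$ is $\d h_j\,\p^mF_{j-1}(\d g_j,\dots,\d g_j)$. Therefore
\begin{equation}\label{eq_top}
\|\p^mF_j\|\le\tfrac12\|\p^mF_{j-1}\|+C'
\end{equation}
with $C'\ge1$ independent of $\eps$.

Apply Lemma~\ref{lemma_int} to $\d F$, with $m-1$ in place of $m$. We obtain $\eta$ and $C''$ such that
\begin{equation}\label{eq_low}
[F]\le\frac{\delta_1}{4C'}\|\p^mF\|+C''\sup_{\mathcal E}|\d F|
\end{equation}
for every $\eta$-dense $\mathcal E$. Let $R$ correspond to $\eta$ by Lemma~\ref{lemma_holes}. Now fix $\eps$ so small that $C''C_R\eps^\theta\le\delta_1/2$, and that
\begin{equation}\label{eq_ind}
[F_j]\le\delta_1,\qquad\|\p^mF_j\|\le2C'
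\end{equation}
holds for $j=j_0$. The latter is possible because the derivatives of $F_{j_0}$ of orders $1$ to $m$ are $O(2^{-j_0})$ by \eqref{eq_dist}.

Assume \eqref{eq_ind} for $j-1$. Then $F_j$ is defined on $B$, and \eqref{eq_top} gives $\|\p^mF_j\|\le2C'$. Use \eqref{eq_low} with $\mathcal E=\{\ell_+\circ D_j\le R\}$. By \eqref{eq_hole}, we get $[F_j]\le\delta_1/2+\delta_1/2$. So \eqref{eq_ind} holds for all $j_0\le j\le k$.

From now on $\eps$ is fixed, and constants may depend on it. Let $l>m$, and suppose that the derivatives of the $F_j$ of order less than $l$ are uniformly bounded. Then \eqref{eq_rec} gives $\|\p^lF_j\|\le\frac12\|\p^lF_{j-1}\|+C_l$. By induction on $l$, all derivatives of $F_j$ are uniformly bounded. By \eqref{eq_F}, so are all derivatives of $\kappa_j\circ D_j$.

\smallskip
\noindent\emph{Step 4. Derivatives in all directions.}
Let $Y_1,Y_2,\dots$ be finitely many smooth vector fields spanning $TN$ at each point. Regard $\kappa_j$ as a map into the Euclidean space containing $\tilde N$. Let $w_j^l$ be the collection of all derivatives $Y_{\mu_1}\cdots Y_{\mu_l}\kappa_j$, with $w^0_j=\kappa_j$. We show by induction on $l$ that all derivatives of $w_j^l\circ D_j$ are bounded on $B$, uniformly in $j$ and $e$. The case $l=0$ is Step~3.

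Near $D_j(B)$ we have $\kappa_j\circ f=\tilde f^{\,i(j)-i(j-1)}\circ\kappa_{j-1}$, and the exponent takes finitely many values. Extend these powers of $\tilde f$ to smooth maps of the ambient space. The pull-back of each $Y_\mu$ by $f$ is a combination of the fields $Y_{\mu'}$ with smooth coefficients. So for $l\ge1$ the chain rule gives
\[
w_j^l\circ f=\mathcal A(\,\cdot\,,w^0_{j-1})\,w^l_{j-1}+\mathcal A'(\,\cdot\,,w^0_{j-1},\dots,w^{l-1}_{j-1}),
\]
where $\mathcal A$ and $\mathcal A'$ belong to a finite list of smooth functions. Thus $W_j=w_j^l\circ D_j$ satisfies the affine recursion
\[
W_j=(A_jW_{j-1}+A_j')\circ g_j .
\]
By the induction hypothesis, $A_j$ and $A'_j$ are uniformly bounded on $B$ together with all their derivatives.

Let $m'$ be any integer with $8^{-m'}\sup_j\|A_j\|\le1/4$. By \eqref{eq_gain} and Lemma~\ref{lemma_int},
\begin{align*}
\|\p^{m'}W_j\|&\le\tfrac14\|\p^{m'}W_{j-1}\|+C\sum_{0\le l'<m'}\|\p^{l'}W_{j-1}\|+C\\
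&\le\tfrac12\|\p^{m'}W_{j-1}\|+C\sup_{\mathcal E}|W_{j-1}|+C
\end{align*}
for every $\eta'$-dense set $\mathcal E$, with some $\eta'>0$. By Lemma~\ref{lemma_holes}, we may take $\mathcal E=\{\ell_+\circ D_{j-1}\le R'\}$ with $R'$ independent of $j$ and $e$. On this set, $W_{j-1}$ is uniformly bounded by the second inequality in \eqref{eq_hole} and Lemma~\ref{lemma_short}.

All derivatives of $W_{j_0}$ are bounded too, by Lemma~\ref{lemma_short}, since $\ell_-$ and $\tilde\ell_-\circ\kappa_{j_0}$ are bounded on $D_{j_0}(B)$. Hence $\|\p^{m'}W_j\|$ is uniformly bounded. Lemma~\ref{lemma_int} then bounds $W_j$ and its derivatives of lower order. Since $m'$ can be taken arbitrarily large, the induction is complete.

In particular, all derivatives of $\kappa_j$ at $z_j$ are uniformly bounded. Finally, let $t_1$ be large, and let $z\in U_{t_1}$ have $\ell_-(z)<\infty$. Its entry point $e$ satisfies $\ell(e)>R_0$, and $z=\Phi^s(z_j)$ with $0\le s<T$ and $j_0\le j\le k$. We take $\kappa_z=\kappa_j\circ\Phi^{-s}$.
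\end{proof}

\section{Proof of the main theorem}\label{sec_5}

The branches $\kappa_z$ at different points need not fit together. We remove the ambiguity by averaging in time.

\begin{lemma}\label{lemma_glue}
There is a smooth map $\kappa_1:N\to\tilde N$ which equals $\kappa_\p$ near $\p N$ and is a section on $N^\circ\setminus K$.
\end{lemma}

\begin{proof}
Assume first that $K\ne\emptyset$. We begin by constructing a section near $K$ which extends smoothly across $K$. In this proof $|\cdot|$ is the Hilbert--Schmidt norm. Choose $0\le\vartheta\in C_0^\infty(\R)$ equal to $1$ at all the values $|\d\kappa_z(z)|^2$, which are bounded by Proposition~\ref{prop_main}. For a branch $\kappa$ defined near $y$, set
\[
\omega(t,y)=\vartheta\big(|\d(\tilde\Phi^t\circ\kappa)(y)|^2\big),\qquad
\tau_\kappa(y)=\frac{\int t\,\omega(t,y)\,\d t}{\int\omega(t,y)\,\d t},
\]
where the integrals are over $-\tilde\ell_-(\kappa(y))<t<\tilde\ell_+(\kappa(y))$. Replacing $\kappa$ by $\tilde\Phi^s\circ\kappa$, with $s$ constant, replaces $\tau_\kappa$ by $\tau_\kappa-s$. So the point
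\[
\kappa_K(y)=\tilde\Phi^{\tau_\kappa(y)}(\kappa(y)),
\]
when it is defined, does not depend on the branch. We may therefore compute it near $z\in U_{t_1}\setminus K$ using $\kappa=\kappa_z$.

Since $\kappa_z$ preserves volume, $\d\kappa_z(z)^{-1}$ is uniformly bounded as well. By \eqref{eq_growth} for $\tilde\Phi$, there is $R$, independent of $z$, such that $\omega(t,y)=0$ for $|t|\ge R$ and $y$ near $z$.

If $\tilde\ell_+(\kappa_z(z))\le R+1$, then \eqref{eq_exit}, with $\kappa_z$ in place of $\kappa_j$, shows that $\d\Phi^{\ell_+(z)}(z)$ is bounded. Then $\ell_+(z)$ is bounded by \eqref{eq_growth}. The same holds for $\ell_-$. Hence there is $t_2\ge t_1$ such that $\tilde\ell_\pm(\kappa_z(z))>R+1$ for all $z\in U_{t_2}\setminus K$. For such $z$, and for $y$ near $z$, both integrals can be taken over $[-R,R]$.

We have $\omega(0,z)=1$, and all derivatives of $\omega$ on $[-R,R]\times\{z\}$ are uniformly bounded. So the denominator is bounded from below. Thus $\kappa_K$ is a section on $U_{t_2}\setminus K$ with bounded derivatives of every order. By Lemma~\ref{lemma_ext}, it extends to a smooth map $U_{t_2}\to\tilde N$.

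Now cover $N$ by $V$, by $U_{t_2}$ if $K\neq\emptyset$, and by the domains of finitely many branches. Take a subordinate partition of unity in which the weight of $V$ equals $1$ near $\p N$ and the weight of $U_{t_2}$ equals $1$ near $K$. Each $\tO(z)$ is an interval with time as an affine parameter, so we can form convex combinations of its points. Let $\kappa_1$ be the resulting convex combination of $\kappa_\p$, $\kappa_K$ and the branches. It is smooth because any two sections differ by a smooth time shift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
(a) Set $\beta=\kappa_1^*\tilde\alpha-\alpha$. This is a smooth one-form on $N$ which vanishes near $\p N$. On $N^\circ\setminus K$ it is locally exact, by \eqref{eq_ds} applied to $\kappa_1$ and a branch. Since $K$ is nowhere dense, $\beta$ is closed on $N$. For $e\in\p_+N\setminus K_+$, the path $\kappa_1\circ\gamma_e$ stays on the orbit issued from $\psi(e)$ and joins its two endpoints. So the integral of $\tilde\alpha$ over it is $\tilde\ell(\psi(e))$, and
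\[
\tilde\ell(\psi(e))-\ell(e)=\int_{\gamma_e}\beta .
\]

Any loop in a fiber of $\pi$ is homotopic to a loop in a fiber over $\bo$, where $\beta=0$. Hence $\beta$ is exact on each fiber. Let $u$ be its fiberwise primitive with mean zero, relative to a smooth family of densities on the fibers. Then $u$ is smooth and vanishes near $\p N$. The form $\beta-\d u$ is closed and annihilates vertical vectors, and the fibers are connected. So $\beta-\d u=\pi^*b$, with $b$ closed and vanishing near $\bo$. This proves \eqref{eq_b}.

(b) Assume $\tilde\ell\circ\psi=\ell$. Then each formula in \eqref{eq_kappa} makes sense wherever the exit time in it is finite, and the two agree when both apply. They define a diffeomorphism $\kappa:N\setminus K\to\tilde N\setminus\tilde K$ which equals $\kappa_\p$ near $\p N$ and is a branch in the interior.

Write $\kappa=\tilde\Phi^s\circ\kappa_1$ on $N^\circ\setminus K$. By \eqref{eq_ds}, $\d s=-\beta$, which is smooth on all of $N$. By Lemma~\ref{lemma_ext}, $s$ extends smoothly across $K$, and therefore so does $\kappa$. Exchanging the two systems, we see that $\kappa^{-1}$ extends smoothly too. By density, the extensions are inverse to each other, and $\kappa^*\tilde\alpha=\alpha$ on $N$.

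Extend $\kappa$ to $T^*M\set$ by homogeneity. Then it preserves $\xi\,\d x$, so it is canonical, and $\kappa^*\tilde H=H$. Any map with the stated properties conjugates the flows. Hence it is given by \eqref{eq_kappa} on the dense set $N\setminus K$, which proves uniqueness.

(c) In case (i), let $e'=-\hat S^H(e)$. Then $\pi\circ\gamma_{e'}$ is $\pi\circ\gamma_e$ traversed backwards, and $\ell(e')=\ell(e)$. Since $\psi(e')=-\hat S^{\tilde H}(\psi(e))$, we also have $\tilde\ell(\psi(e'))=\tilde\ell(\psi(e))$. So the integral in \eqref{eq_b} equals its own negative.

In case (ii), $b$ is the differential of a function vanishing on $\bo$.

In case (iii), by Lemma~\ref{lemma_bdry} it is enough to show that each component of $\p_+N$ has a glancing point in its closure. If one did not, it would be a component of $\p N$ and would contain a whole fiber. In coordinates with $\rho=x^n$, however, $X\rho=H_{\xi_n}$ is negative at the point of the fiber where $\xi_n$ is smallest.
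\end{proof}

\section{Rigidity of Finsler manifolds and of surfaces of Anosov type}\label{sec_6}

\subsection{Finsler manifolds}
Let $F$ be a Finsler metric on $M$, and let $H=\frac12(F^*)^2$, so that $H_{\xi\xi}>0$. The Legendre transform $\mathcal L_F$ conjugates the geodesic flow of $F$ to the flow of $H$. Thus \eqref{A1} and \eqref{A2} are conditions on the geodesic flow.

By \cite[Lemma~5.1]{ES} and its proof, $\iota^*$ maps each of $\p_\pm N$ diffeomorphically onto the interior of the bundle of convex bodies $\mathcal B=\iota^*(\p N)\subset T^*\bo$. Let $\zeta_\pm$ be the inverses. The scattering relation of \cite{ES} is the partially defined map
\[
S^F=\iota^*\circ\hat S^H\circ\zeta_+
\]
of $T^*\bo$, and the travel time is $\ell\circ\zeta_+$. For a Riemannian metric, $\mathcal B$ is the unit coball bundle of $\bo$, and these are the usual lens data. The equality $S^F=S^{\tilde F}$ includes the equality of the domains.

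\begin{lemma}\label{lemma_psi}
Let $F$ and $\tilde F$ satisfy \eqref{A1} and \eqref{A2}, with $S^F=S^{\tilde F}$. Then the map $\psi=\tilde\zeta_\pm\circ\iota^*$ on $\p_\pm N$ extends to a boundary identification, relative to which $H$ and $\tilde H$ have the same scattering relation. It is odd if $F$ and $\tilde F$ are reversible.
\end{lemma}

\begin{proof}
Since $K_+$ is invariant and nowhere dense, the domain of $S^F$ is dense in $\mathcal B$. Hence $\mathcal B=\tilde{\mathcal B}$, and $\psi$ is defined. Only its smoothness at $\p_0N$ needs proof.

At a glancing point, in boundary coordinates, $H_{\xi_n}=0$ and $H_{\xi_n\xi_n}>0$. By the preparation theorem, $\p N$ is given nearby by
\[
(\xi_n-\mu(x',\xi'))^2=p(x',\xi'),
\]
with $\pm(\xi_n-\mu)>0$ on $\p_\pm N$. We have $\d p\ne0$ because $H_\xi\ne0$, and $\mathcal B=\{p\ge0\}$ locally by convexity. The same holds for $\tilde H$ over the same point of $\p\mathcal B$. As $p$ and $\tilde p$ define the same domain, $\tilde p=h^2p$ with $h>0$ smooth. So $\psi$ is given by $\xi_n\mapsto\tilde\mu+h(\xi_n-\mu)$, which is smooth and has a smooth inverse.
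\end{proof}

Theorem~\ref{thm_main} now gives the following.

\begin{theorem}[Global rigidity of Finsler manifolds]\label{thm_F}
Let $(M,F)$ and $(\tilde M,\tilde F)$ be compact connected Finsler manifolds with a common boundary, satisfying \eqref{A1} and \eqref{A2}, and let $S^F=S^{\tilde F}$. Assume that both metrics are reversible, or that $F$ is non-trapping, or that the travel times agree. Then the travel times agree, and there is a homogeneous canonical transformation $\kappa$, with $\iota^*\circ\kappa=\iota^*$ over $\bo$, such that
\[
\phi=\mathcal L_{\tilde F}^{-1}\circ\kappa\circ\mathcal L_F:\ TM\set\to T\tilde M\set
\]
is a diffeomorphism which satisfies $\phi^*\tilde F=F$ and conjugates the geodesic flows.
\end{theorem}

\subsection{Surfaces of Anosov type}
Let $g$ be a Riemannian metric of Anosov type, that is, one with \eqref{A1}, \eqref{A2} and no conjugate points. Each homotopy class of curves joining two given boundary points contains a unique geodesic, see \cite[Lemma~2.2]{GM}. Its length, as a function of the endpoints and of the class, is the \emph{marked boundary distance}.

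We use two known results. The first is the theorem of Erchenko and Lefeuvre \cite[Theorem~1.1]{EL}: two metrics of Anosov type on a compact connected oriented surface, with the same marked boundary distance, are isometric by a diffeomorphism fixing the boundary pointwise. The second is classical, see \cite[Theorem~13.1]{He}. If a map between compact connected surfaces restricts to a diffeomorphism of their non-empty boundaries and induces an isomorphism of the fundamental groups, then it is homotopic to a diffeomorphism relative to the boundary.

\begin{theorem}[Scattering rigidity of surfaces of Anosov type]\label{thm_surf}
Let $(M,g)$ and $(\tilde M,\tilde g)$ be smooth compact connected Riemannian surfaces of Anosov type with a common boundary and the same scattering relation. Then there is an isometry of $(M,g)$ onto $(\tilde M,\tilde g)$ which is the identity on the boundary.
\end{theorem}

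\begin{proof}
Riemannian metrics are reversible. So Theorem~\ref{thm_F} gives a diffeomorphism $\kappa:N\to\tilde N$ which conjugates the flows and maps the fiber over each $x\in\bo$ onto the fiber over $x$. Since $\bo\ne\emptyset$, the bundle $N\to M$ has a smooth right inverse $\sigma:M\to N$. Set
\[
P=\tilde\pi\circ\kappa\circ\sigma:M\to\tilde M .
\]
This map is the identity on $\bo$. The group $\pi_1(M)$ is the quotient of $\pi_1(N)$ by the subgroup generated by a boundary fiber, and similarly for $\tilde M$. Hence $\kappa$ induces an isomorphism $\pi_1(M)\to\pi_1(\tilde M)$, and this isomorphism is $P_*$. So $P$ is homotopic, relative to the boundary, to a diffeomorphism $\Psi$.

Let $c$ be a $g$-geodesic between boundary points, and let $\gamma$ be the corresponding orbit in $N$. Then $\tilde c=\tilde\pi\circ\kappa\circ\gamma$ is a $\tilde g$-geodesic with the same endpoints and the same length. The curves $\gamma$ and $\sigma\circ c$ are two lifts of $c$, so they are homotopic through lifts of $c$. During this homotopy the endpoints move in fibers over the boundary, and $\tilde\pi\circ\kappa$ collapses those fibers to points. Therefore $\tilde c$ is homotopic with fixed endpoints to $P\circ c$, and hence to $\Psi\circ c$. Thus $g$ and $\Psi^*\tilde g$ have the same marked boundary distance.

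If $M$ is orientable, the theorem of Erchenko and Lefeuvre finishes the proof. If not, apply it to the lifts of $g$ and $\Psi^*\tilde g$ to the orientation cover. An isometry fixing the boundary pointwise is unique, so it commutes with the deck transformation and descends to $M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} R.~Bowen and D.~Ruelle. The ergodic theory of Axiom A flows. \emph{Invent. Math.}, 29:181--202, 1975.

\bibitem{CGL} M.~Ceki\'c, C.~Guillarmou, and T.~Lefeuvre. Local lens rigidity for manifolds of Anosov type. \emph{Anal. PDE}, 17(8):2737--2795, 2024.

\bibitem{CH} C.~B. Croke and P.~Herreros. Lens rigidity with trapped geodesics in two dimensions. \emph{Asian J. Math.}, 20:47--57, 2016.

\bibitem{CW} C.~B. Croke and H.~Wen. Scattering data versus lens data on surfaces. arXiv:1508.03081.

\bibitem{DG} S.~Dyatlov and C.~Guillarmou. Pollicott--Ruelle resonances for open systems. \emph{Ann. Henri Poincar\'e}, 17:3089--3146, 2016.

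\bibitem{ES} N.~Eptaminitakis and P.~Stefanov. Scattering rigidity for Hamiltonian systems with an application to Finsler geometry. arXiv:2603.06877.

\bibitem{EL} A.~Erchenko and T.~Lefeuvre. Marked boundary rigidity for surfaces of Anosov type. \emph{Math. Z.}, 306, 2024. arXiv:2305.06893.

\bibitem{FH} T.~Fisher and B.~Hasselblatt. \emph{Hyperbolic Flows}. European Mathematical Society, 2019.

\bibitem{FL} A.~Florio and M.~Leguil. Smooth conjugacy classes of 3D Axiom A flows. arXiv:2010.04120.

\bibitem{GGJ} Y.~Guedes Bonthonneau, C.~Guillarmou, and M.~J\'ez\'equel. Scattering rigidity for analytic metrics. arXiv:2201.02100.

\bibitem{G} C.~Guillarmou. Lens rigidity for manifolds with hyperbolic trapped sets. \emph{J. Amer. Math. Soc.}, 30:561--599, 2017.

\bibitem{GM} C.~Guillarmou and M.~Mazzucchelli. Marked boundary rigidity for surfaces. \emph{Ergodic Theory Dynam. Systems}, 38:1459--1478, 2018.

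\bibitem{He} J.~Hempel. \emph{3-Manifolds}. Annals of Mathematics Studies 86. Princeton University Press, 1976.

\bibitem{Katz} G.~Katz. Recovering contact forms from boundary data. arXiv:2309.14604.

\bibitem{Mi} R.~Michel. Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques. \emph{Invent. Math.}, 65:71--83, 1981.

\bibitem{NS} L.~Noakes and L.~Stoyanov. Rigidity of scattering lengths and travelling times for disjoint unions of strictly convex bodies. \emph{Proc. Amer. Math. Soc.}, 143:3879--3893, 2015.

\bibitem{Parry} W.~Parry. Synchronisation of canonical measures for hyperbolic attractors. \emph{Comm. Math. Phys.}, 106:267--275, 1986.

\bibitem{PU} L.~Pestov and G.~Uhlmann. Two dimensional compact simple Riemannian manifolds are boundary distance rigid. \emph{Ann. of Math.}, 161:1093--1110, 2005.

\bibitem{SUV} P.~Stefanov, G.~Uhlmann, and A.~Vasy. Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge. \emph{Ann. of Math.}, 194:1--95, 2021.

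\bibitem{St} S.~Sternberg. Local contractions and a theorem of Poincar\'e. \emph{Amer. J. Math.}, 79:809--824, 1957.

\bibitem{Wen} H.~Wen. Simple Riemannian surfaces are scattering rigid. \emph{Geom. Topol.}, 19:2329--2357, 2015.

\bibitem{Wh} H.~Whitney. Differentiable even functions. \emph{Duke Math. J.}, 10:159--160, 1943.

\end{thebibliography}

\end{document}
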